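\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\Ck}{{\mathcal C}}
\newcommand{\Dk}{{\mathcal D}}
\newcommand{\Fk}{{\mathcal F}}
\newcommand{\Gk}{{\mathcal G}}
\newcommand{\Kk}{{\mathcal K}}
\newcommand{\Lk}{{\mathcal L}}
\newcommand{\Ok}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Square Sturmian Hamiltonians]{Absolute Continuity of the Density of States for Square Sturmian Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The density of states measure of a square Sturmian Hamiltonian is shown to be absolutely continuous for all pairs of coupling constants below an absolute threshold, provided that the partial quotients of both frequencies obey $\sum_{j\le n}(\log a_j)^p=O(n)$ for some $p>1$. This covers the golden mean, all frequencies of bounded type, and almost every frequency. For $p=1$ the statement fails at every coupling. For almost every frequency we also determine the type of the measure at all couplings off a critical curve.
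\end{abstract}

\maketitle

\section{Introduction}

\subsection{Separable Quasicrystal Models}

An electron in a one-dimensional quasicrystal is commonly modeled by the Sturmian Hamiltonian
$$
[H_{\alpha,\lambda,\omega}\psi](n)=\psi(n+1)+\psi(n-1)+\lambda\chi_{[1-\alpha,1)}(n\alpha+\omega \bmod 1)\psi(n)
$$
in $\ell^2(\Z)$. Here the frequency $\alpha=[0;a_1,a_2,\ldots]$ is irrational and $\lambda>0$. The spectrum is a Cantor set of zero measure \cite{BIST}, so the density of states measure $\nu_{\alpha,\lambda}$ is singular. The simplest planar model is the square Sturmian Hamiltonian $H_{\alpha_1,\lambda_1,\omega_1}\otimes I+I\otimes H_{\alpha_2,\lambda_2,\omega_2}$ in $\ell^2(\Z^2)$. By \cite[Appendix~A]{DGS}, its density of states measure is
\begin{equation}\label{e.conv}
\nu^{(2)}=\nu_{\alpha_1,\lambda_1}*\nu_{\alpha_2,\lambda_2}.
\end{equation}

In the Fibonacci case $\alpha_1=\alpha_2=\frac{\sqrt5-1}2$, Damanik, Gorodetski, and Solomyak \cite{DGS} proved that $\nu^{(2)}$ is absolutely continuous for almost every pair of small coupling constants. Together with \cite{DGY}, their method covers almost every pair for which the dimensions of the factors add up to more than one; see also \cite{DG}. They asked whether the exceptional pairs can be removed, what happens when $\lambda_1=\lambda_2$, and what is true for other frequencies.

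We address these questions together. Call $\alpha$ \emph{tame} if
\begin{equation}\label{e.tame}
\sum_{j\le n}(\log a_j)^p=O(n)\quad\text{for some }p>1.
\end{equation}
Call it \emph{regular} if, in addition, every finite string of integers has a limiting frequency in $(a_j)$. All numbers of bounded type are tame. Quadratic irrationals are regular, and so is almost every $\alpha$, by the ergodic theorem for the Gauss map. We prove the following.
\begin{itemize}
\item There is an absolute constant $\lambda^*>0$ such that $\nu^{(2)}$ is absolutely continuous for all tame $\alpha_1,\alpha_2$ and all $\lambda_1,\lambda_2\in(0,\lambda^*)$ (Theorem~\ref{t.small}).
\item For regular frequencies and arbitrary couplings, $\nu^{(2)}$ is absolutely continuous if the dimensions of the factors add up to more than one, and singular if they add up to less than one (Theorem~\ref{t.all}).
\item The first statement is false for general frequencies, and $p>1$ cannot be relaxed to $p=1$. There is an $\alpha$ with $\sum_{j\le n}\log a_j=o(n)$ such that, for $\alpha_1=\alpha_2=\alpha$, the measure $\nu^{(2)}$ is singular at all positive couplings (Theorem~\ref{t.counter}).
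\end{itemize}
We do not decide the case where the dimensions add up to exactly one.

\subsection{Convolutions of Singular Measures and Nonlinearity}

The proof in \cite{DGS} integrates over a parameter and therefore loses a null set. Recently Algom, Rodriguez Hertz, and Wang \cite{ARW} treated individual convolutions. They proved absolute continuity when one factor is self-conformal for a nonlinear $C^2$ iterated function system, the other is self-conformal or Ahlfors regular, and the dimensions add up to more than one. They renormalize the frequency pieces of the convolution in $L^1$ and let the contraction ratios play the role of the parameter in Marstrand's theorem. Jin and Sahlsten \cite{JS} found a related idea independently. Our criterion in Section~\ref{s.crit} uses this mechanism. We add a stopping argument, which allows the second factor to be any exact-dimensional measure.

Sturmian measures lie outside the scope of \cite{ARW}. Already in the Fibonacci case the stable holonomies need not be $C^2$. Leclerc \cite{L}, building on Tsujii and Zhang \cite{TZ}, overcame this difficulty to obtain power Fourier decay for the weakly coupled Fibonacci Hamiltonian, and hence absolute continuity of high convolution powers. The mixed differences studied below are versions of the temporal distance function used there, and the cancellation argument in our appendix adapts that of Dolgopyat \cite{D}. For a general frequency there are two further obstacles. The renormalization is not stationary and has unbounded steps, and there is no periodic orbit at which nonlinearity could be checked. We establish nonlinearity through a removable singularity argument for the escape rate of the traces.

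For the one-dimensional operators, the band structure was described by Raymond \cite{R} for $\lambda>4$ and by Band, Beckus, and Loewy \cite{BBL} for all $\lambda$. Cao and Qu \cite{CQ} proved that $\nu_{\alpha,\lambda}$ is exact-dimensional for almost every $\alpha$ when $\lambda\ge24$. This can fail even for bounded type \cite{Q}. Non-stationary trace maps are studied in \cite{Lu,JL,Cone}. We prove the one-dimensional facts we need directly, from an explicit three-term equation. The underlying continued fractions, with entries of modulus at least two, and the way they are counted are familiar from the theory of two-bridge knots \cite{HT,O}.

\subsection{Structure of the Paper}

Section~\ref{s.crit} contains the criterion. Section~\ref{s.model} constructs a symbolic model for $\nu_{\alpha,\lambda}$, and Section~\ref{s.conv} verifies the criterion for it. The main theorems are proved in Section~\ref{s.main}, and Section~\ref{s.open} lists what remains open. The cancellation lemma is proved in the appendix.

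\section{A Criterion for the Absolute Continuity of a Single Convolution}\label{s.crit}

Let $d\in[0,1]$. A compactly supported probability measure $\eta$ on $\R$ has \emph{window dimension at least $d$} if for $\eta$-a.e.\ $x$, every $\delta>0$, and all large $\ell$,
$$
\eta(B(x,e^{-\ell'}))\le e^{\delta\ell-d(\ell'-\ell)}\,\eta(B(x,e^{-\ell}))\qquad\text{for }\ell\le\ell'\le2\ell .
$$
A measure of exact dimension $d$ has this property.

\begin{prop}\label{p.crit}
Let $E$ be a bounded random variable whose law $\nu$ has window dimension at least $d$. Let $\Fk_n$ be a refining sequence of finite partitions of the probability space, and let $\Ck_n$ be a partition coarser than $\Fk_n$. Let $E_n,S_n$ be $\Fk_n$-measurable, with $|E-E_n|\le Ce^{-S_n}$. Let $s_n\asymp n$ be numbers with $s_{n+1}/s_n\to1$, and let $\gamma>0$. Suppose that for almost every sample point the following hold.
\begin{itemize}
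\item[(i)] $S_n=s_n+o(n)$, and the atom of $\Fk_n$ containing the point has probability at least $e^{-o(n)}\nu(B(E,e^{-s_n}))$.
\item[(ii)] For large $n$, the atom $U$ of $\Ck_n$ containing the point satisfies
\begin{equation}\label{e.spread}
\PP(S_n\in J\mid U)\le C|J|\quad\text{for all intervals $J$ with }|J|\ge e^{-\gamma n}.
\end{equation}
Moreover, the conditional laws of $e^{S_n}(E-E_n)$ on any two atoms of $\Fk_n$ in $U$ are, up to a reflection, within Wasserstein distance $Ce^{-\gamma n}$.
\end{itemize}
Then $\nu*\eta$ is absolutely continuous for every $\eta$ of window dimension at least $d'>1-d$.
\end{prop}

\begin{proof}
Put $c=d+d'-1$. Fix $\eps\in(0,\frac1{10})$ with $8\eps s_n\le\gamma n$ for large $n$, and then $\delta>0$ small compared with $c\eps$. Choose $n_i$ so that $\ell_i:=s_{n_i}\sim(1+\eps)^i$. Let $Y$ be an independent variable with law $\eta$, and let $Q_i$ be the dyadic interval containing $Y$ with length in $(\frac12e^{-\ell_i},e^{-\ell_i}]$. Let $\mu_i$ be the conditional law of $E+Y$ given $\Fk_{n_i}$ and $Q_i$. Let $\psi_i$ be a fixed smooth compactly supported probability density, rescaled to width $e^{-\ell_{i+1}}$. Set
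$$
e_i=\|\mu_i*(\psi_{i+1}-\psi_i)\|_1 .
$$

\emph{Step 1. It suffices to show that $\sum e_i<\infty$ almost surely.} Let $\Omega_i=\{\sum_{j\le i}e_j\le M\}$, and let $\pi_i$ be the image of $\PP|_{\Omega_i}$ under $E+Y$. Since $\Omega_i$ is determined by $\Fk_{n_i}$ and $Q_i$,
$$
\sum_i\|\pi_{i+1}*\psi_{i+1}-\pi_i*\psi_i\|_1\le\sum_i\big(\PP(\Omega_i\setminus\Omega_{i+1})+\EE[e_i\mathbf 1_{\Omega_i}]\big)\le1+M .
$$
So $\pi_i*\psi_i$ converges in $L^1$. Its weak limit is the image of $\PP|_{\bigcap\Omega_i}$. Now let $M\to\infty$.

\emph{Step 2. Good parts.} Let $A\in\Fk_{n_i}$. Call an atom of $\Fk_{n_{i+3}}$ in $A$ good if $E$ varies on it by at most $e^{-\ell_{i+2}}$ and takes on it a value $x$ with
$$
\PP(|E-x|\le e^{-\ell}\mid A)\le e^{\delta\ell_i-d(\ell-\ell_i)}\qquad(\ell_i\le\ell\le\ell_{i+2}).
$$
By (i), almost every point lies in a good atom for all large $i$. Let $b_i$ be the conditional probability of the other atoms given $\Fk_{n_i}$. L\'evy's conditional Borel--Cantelli lemma, applied in each residue class of $i$ modulo $3$, gives $\sum b_i<\infty$ almost surely.

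Define good dyadic intervals and numbers $b_i'$ for $Y$ in the same way. The event $\eta(Q_i)<e^{-\delta\ell_i/2}\eta(5Q_i)$ has probability at most $5e^{-\delta\ell_i/2}$, so the same reasoning gives $\sum b_i'<\infty$.

\emph{Step 3. Averaging over the scale.} Fix $i$ and write $n=n_i$, $\ell=\ell_i$. Fix $Q_i$ and an atom $U$ with the properties in (ii). Among the atoms of $\Fk_n$ in $U$ with $|S_n-\ell|\le\delta\ell$, let $A_0$ minimize $b_i$. Magnify by $e^\ell$. The good parts of the conditional laws of $E$ on $A_0$ and of $Y$ on $Q_i$ become, after translation, measures $\sigma_1,\sigma_2$ on $[-Ce^{\delta\ell},Ce^{\delta\ell}]$. Put $m=\ell_{i+1}-\ell\sim\eps\ell$ and $m'=\ell_{i+2}-\ell\le3\eps\ell$. Then $\sigma_1(J)\le Ce^{\delta\ell}|J|^d$ when $|J|\ge e^{-m'}$, and therefore
$$
\int_{|\xi|\le\Xi}|\widehat\sigma_1|^2\,d\xi\le Ce^{\delta\ell}\,\Xi\,\min(\Xi,e^{m'})^{-d}.
$$
The same holds for $\sigma_2$ with $d'$. The function $\psi_{i+1}-\psi_i$ becomes a kernel $k$ with $|\widehat k(\xi)|\le C\min(e^{-m}|\xi|,1,e^{m'}/|\xi|)$ and $\|k'\|_1\le Ce^{m'}$.

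For $|t|\le T:=2\delta\ell+1$, let $\Psi(t)$ be the sum of $\|\sigma*\sigma_2*k\|_1$ over the two dilates $\sigma$ of $\sigma_1$ by $\pm e^t$. By Cauchy--Schwarz, Plancherel, and a dyadic decomposition in $\xi$,
\begin{align*}
\Big(\int_{-T}^T\Psi\Big)^2&\le e^{O(\delta\ell)}\int|\widehat k(\xi)\widehat\sigma_2(\xi)|^2\int_{-T}^T|\widehat\sigma_1(e^t\xi)|^2\,dt\,d\xi\\
&\le e^{O(\delta\ell)}\sum_{\Xi=1,2,4,\ldots}\frac{\Xi\,\min(e^{-m}\Xi,1,e^{m'}/\Xi)^2}{\min(\Xi,e^{m'})^{1+c}}\le e^{O(\delta\ell)-cm}.
\end{align*}
The Lipschitz constant of $\Psi$ is at most $e^{m'+O(\delta\ell)}$. Let $\Psi_i=\Psi(S_n(A_0)-S_n)$ where $U$ satisfies (ii) and $|S_n-\ell|\le\delta\ell$, and let $\Psi_i=0$ elsewhere. By \eqref{e.spread},
$$
\EE\Psi_i\le e^{O(\delta\ell)}\big(e^{-cm/2}+e^{m'-\gamma n}\big),
$$
which is summable in $i$. Finally, by the last part of (ii) and the choice of $A_0$, almost surely
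$$
e_i\le2b_i+2b_i'+\Psi_i+e^{m'-\gamma n+O(\delta\ell)}
$$
for all large $i$. Hence $\sum e_i<\infty$.
\end{proof}

\section{A Hyperbolic Model for Sturmian Spectra}\label{s.model}

Fix an irrational $\alpha\in(0,1)$ and $\lambda=2\kappa>0$. Constants implied by $\lesssim$, $\asymp$, and $O(\cdot)$ depend only on $\lambda$, and on $\alpha$ where \eqref{e.tame} is used.

\subsection{Admissible Words}

Let $p_n/q_n$ be the convergents of $\alpha$, with $q_{-1}=0$ and $q_0=1$. Put
$$
m_n=|q_n\alpha-p_n|,\qquad T_n=m_{n-2}/m_{n-1}=[a_n;a_{n+1},\ldots],\qquad\bu_n=(p_{n-1},q_{n-1}).
$$
A \emph{letter} is a pair $(b,c)$, where $b$ is an integer with $|b|\ge2$ and the \emph{label} is $c=(\frac{|b|}2-j)\pi$ with $j\in\{1,\ldots,|b|-1\}$. A word $w$ consisting of an initial symbol $\iota\in\{0,1\}$ and letters $(b_i,c_i)$, $0\le i<k$, defines a path
$$
\bv_{-1}=(1,0),\qquad\bv_0=(\iota,1),\qquad\bv_{i+1}=b_i\bv_i-\bv_{i-1}.
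$$
If $\bv_i=(p,q)$, put $\beta_i=p-q\alpha$ and $t_i=\beta_{i-1}/\beta_i$. Then $t_i=b_i-1/t_{i+1}$. The word is \emph{admissible} if $|b_i-t_i|<1$ for all $i<k$. Its admissible continuations depend only on $t_k$.

Put $m(w)=|\beta_{k-1}|-|\beta_k|$. As $\sigma=(b,c)$ runs through the admissible next letters, the intervals with centers $\beta_kc$ and lengths $\pi m(w\sigma)$ tile the interval with center $0$ and length $\pi m(w)$. Indeed, after division by $\pi|\beta_k|$, there are $\lfloor|t_k|\rfloor$ intervals of length $\{|t_k|\}$ alternating with $\lfloor|t_k|\rfloor-1$ intervals of length $1-\{|t_k|\}$, and consecutive centers are $\frac12$ apart. So the masses $m(w)$ define a probability measure $\PP$ on infinite admissible words, and
\begin{equation}\label{e.zeta}
\text{given $w$, the sum }\zeta_k=\sum_{i\ge k}\beta_ic_i\text{ is uniform on }\big[-\tfrac\pi2m(w),\tfrac\pi2m(w)\big].
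\end{equation}

For $e\in\{0,1\}$, we say that $w$ ends at the \emph{station} $(n,e)$, of \emph{level} $n$, if $\bv_k=\pm\bu_n$ and $t_k=(-1)^n(T_n+e)$. The recursion for $t_i$ shows that two kinds of moves leave this station.
\begin{itemize}
\item A short move is one letter with $|b|=a_n+e$. There are $a_n+e-1$ of them, and they lead to $(n+1,0)$.
\item A long move is one letter with $|b|=a_n+e+1$, followed by $a_{n+1}-1$ forced letters with $|b|=2$. There are $a_n+e$ of them, and they lead to $(n+2,1)$. They \emph{skip} the level $n+1$.
\end{itemize}
The symbol $\iota=0$ starts at $(1,0)$. The symbol $\iota=1$ skips level $1$ and leads to $(2,1)$. A path that skips level $n$ contains both $\pm(\bu_{n+1}-\bu_n)$ and $\pm\bu_{n+1}$.

Let $I_n$ be the indicator that level $n$ is skipped. Let $w_n$ be the shortest prefix of the random word that ends at a station of level at least $n$. This station, the \emph{cut} at $n$, is $(n,0)$, $(n,1)$, or $(n+1,1)$.

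\begin{lemma}\label{l.chain}
{\rm (a)} There are $q_{n-2}$ words ending at $(n,1)$, each of mass $m_{n-2}$. There are $q_{n-1}-q_{n-2}$ words ending at $(n,0)$, each of mass $m_{n-2}-m_{n-1}$. In particular, $\frac1{a_n+2}\le\EE I_n\le\frac1{a_n}$.

{\rm (b)} If $s$ is a station of level $n$ and $s'$ is a station of level $j\ge n+6$, then $\PP(s'\mid s)/\PP(s')$ is bounded below and equals $1+O(e^{-c(j-n)})$, with absolute constants.
\end{lemma}

\begin{proof}
Let $y_j$ count the words ending at level $j$, and $z_j$ those ending at $(j,1)$. Then
$$
z_{j+2}=a_jy_j+z_j,\qquad y_{j+1}-z_{j+1}=(a_j-1)y_j+z_j,
$$
and (a) follows by induction.

For (b), count only the continuations from $s$. The same recursion gives $z_{j+1}=y_j\pm1$ and $y_{j+1}=a_jy_j+y_{j-1}$ for $j>n$. Hence $y_j/q_{j-1}$ is constant up to a factor $2$ for $j\ge n+2$, and $y_j\ge2$ for $j\ge n+4$. Thus $\PP(s'\mid s)/\PP(s')$ is comparable to a number independent of $s'$. Summing over the three possible cuts at $j$ shows that this number is comparable to $1$. This is Doeblin's condition. It makes the oscillation in $s$ of the ratio contract by a fixed factor every seven levels.
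\end{proof}

\subsection{Traces}

Send the two generators of a free group to the transfer matrices $\left(\begin{smallmatrix}E&-1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}E-\lambda&-1\\1&0\end{smallmatrix}\right)$, and abelianize them to $(0,1)$ and $(1,1)$. A primitive vector $\bv\in\Z^2$ comes from a unique conjugacy class of primitive elements. Let $X_\bv(E)$ be half its trace. Put $K(x,y)=\kappa^2+(1-x^2)(1-y^2)$. Then $X_{(1,0)}=1$, and for every basis $\bv,\bv'$ of $\Z^2$ the Fricke identities read
\begin{equation}\label{e.fricke}
X_{\bv+\bv'}+X_{\bv-\bv'}=2X_\bv X_{\bv'},\qquad(X_{\bv+\bv'}-X_\bv X_{\bv'})^2=K(X_\bv,X_{\bv'}).
\end{equation}
The polynomial $2X_{\bu_n}$ is the discriminant of the periodic operator with frequency $p_{n-1}/q_{n-1}$. By Floquet theory it has $q_{n-1}$ simple real zeros, one in each band. So the normalized counting measures of these zeros converge to $\nu_{\alpha,\lambda}$.

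Let $\D_R=\{|x|<R\}$ and $\D=\D_1$. Put $R=(1+\kappa^2/2)^{1/4}$ and $\theta=1/R$. The function $h(x)=\big(\frac{1-x^2}{1+\kappa^2-x^2}\big)^{1/2}$ satisfies $|h|\le\theta^2$ on $\D$. Hence
$$
F(x,u)=\arcsin(uh(x)),\qquad Z(u,x)=ux+\sqrt{K(x,u)}
$$
are holomorphic for $x\in\D$, $u\in\D_R$. Here $K=(1+\kappa^2-x^2)(1-u^2h^2)$ has modulus $\asymp1$, and $\partial_uF=\sqrt{1-x^2}/\sqrt K$. Our basic equation is
\begin{equation}\label{e.orbit}
b_i\arcsin x_i=c_i+F(x_i,x_{i-1})+F(x_i,x_{i+1}).
\end{equation}
Estimates are stated on the closed disc $\Dk$ of radius $\sqrt R$. The proofs work for every radius in $(1,R)$, so Cauchy estimates may be used freely.

\begin{lemma}\label{l.phi}
For each letter $(b,c)$ and $u,v\in\D_R$, the equation $b\arcsin x=c+F(x,u)+F(x,v)$ has a unique solution $x=\Phi(u,v)\in\D$. It is holomorphic in $u,v$, and real for real $u,v$. On $\Dk^2$,
$$
|\partial_1\Phi|\asymp|\partial_2\Phi|\asymp\rho:=\cos^2(c/b)/|b|\ge|b|^{-3}.
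$$
\end{lemma}

\begin{proof}
The domain $\arcsin\D$ is convex, because for $f=\arcsin$ the function $1+xf''/f'=1/(1-x^2)$ has positive real part. The domain is symmetric, and its closure contains $\pm\frac\pi2$. We have $|c|\le(|b|-2)\frac\pi2$, and $F$ takes values in a compact subset of the domain. So $s\mapsto(c+F(\sin s,u)+F(\sin s,v))/b$ maps $\arcsin\D$ into a compact subset of itself. It therefore has a unique fixed point, which is attracting. Moreover,
$$
\partial_1\Phi=\frac{\cos^2s}{\sqrt{K(x,u)}\,\big(b-\partial_sF(x,u)-\partial_sF(x,v)\big)}.
$$
Since $\partial_sF=O(1)$ and $s=c/b+O(|\cos s|/|b|)$, the estimate follows for large $|b|$. For the finitely many other letters it follows by compactness.
\end{proof}

By the Schwarz lemma, $\Phi$ contracts by the factor $\theta$ when $\D_R$ carries the hyperbolic metric and $\D_R^2$ the maximum metric. So for any string $\sigma$ of letters, and any left and right boundary values $u,v\in\D_R$, the system \eqref{e.orbit} has a unique solution with entries in $\D$. The influence of a boundary value at distance $j$ is $O(\theta^j)$. Let $P_\sigma(u,v)$ and $Q_\sigma(u,v)$ be the first and last entries of the solution. For the empty string, $P=v$ and $Q=u$. For an admissible word $w$, put
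$$
E_w(v)=2P_w(1,v)+\iota\lambda,\qquad g_w(v)=Q_w(1,v).
$$

\begin{lemma}\label{l.coding}
Let $(x_i)$ be the solution for $w$ with $x_{-1}=1$ and $x_k=v$. Then $X_{\bv_i}(E_w(v))=\pm x_i$ for $i\le k$. The sets $E_w(\D_R)$, with $w$ ending at level $n$, partition $X_{\bu_n}^{-1}(\D_R)$. The law of $E=\lim E_{w_n}(0)$ under $\PP$ is $\nu_{\alpha,\lambda}$.
\end{lemma}

\begin{proof}
For the first claim we may take $v\in(-1,1)$. We show that there are signs $\eps_i$, depending only on the letters before the $i$-th, such that
$$
(X_{\bv_{i-1}},X_{\bv_i},X_{\bv_i-\bv_{i-1}})=\big(\eps_{i-1}x_{i-1},\ \eps_ix_i,\ \eps_{i-1}\eps_iZ(x_{i-1},x_i)\big).
$$
For $i=0$ the left side is $(1,x_0,x_0+\kappa)$, as required. Assume the claim for $i$, and write $x_i=\cos\vartheta$ with $0<\vartheta<\pi$. Then
$$
\eps_i^j\eps_{i-1}X_{j\bv_i-\bv_{i-1}}=\sin\big(j\vartheta+F(x_i,x_{i-1})\big)/h(x_i)\qquad(j\in\Z),
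$$
since both sides obey the same recursion and agree for $j=0,1$. By \eqref{e.orbit}, $b_i\vartheta+F(x_i,x_{i-1})=l\pi-F(x_i,x_{i+1})$, where $l=\frac{b_i}2-\frac{c_i}\pi\in\Z$. So for $j=b_i$ and $j=b_i-1$, the right side equals $(-1)^{l+1}x_{i+1}$ and $(-1)^{l+1}Z(x_i,x_{i+1})$, respectively. This completes the induction.

Thus each word ending at level $n$ gives a zero $E_w(0)$ of $X_{\bu_n}$, continuous in $\lambda$. Suppose that two different words give the same zero for one $\lambda$. Since the zeros are always simple, they do so for all $\lambda>0$. Then they have the same $\iota$, and the same $x_i$ at the first letter where they differ. As $\lambda\to\infty$, we have $x_i\to\sin(c_i/b_i)$, so the two letters have the same ratio $c/b$. This is impossible, because their values of $b$ are equal or consecutive.

So the maps $v\mapsto E_w(\pm v)$ are $q_{n-1}$ distinct inverse branches of a polynomial of degree $q_{n-1}$. This proves the second claim. By Lemma~\ref{l.chain}, the uniform measure on the words ending at level $n$ converges to $\PP$, which proves the third.
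\end{proof}

\subsection{Distortion}

Put $r_\sigma=|\partial_2P_\sigma(0,0)|$. Let $\Lk_\sigma=\log(\pm\partial_2P_\sigma)$, with the sign and branch that make it real at real points. Denote by $x,y$ the entries at the last letter of $\sigma$ and the first letter of $\tau$ in the solution for $\sigma\tau$. The chain rule gives
\begin{equation}\label{e.comp}
\Lk_{\sigma\tau}(u,v)=\Lk_\sigma(u,y)+\Lk_\tau(x,v)-\log\big(1-\partial_2Q_\sigma(u,y)\,\partial_1P_\tau(x,v)\big).
\end{equation}
The product in the last term is the multiplier of a fixed point, and its modulus is at most $\theta$.

\begin{lemma}\label{l.dist}
On $\Dk^2$ we have $|\partial_2P_\sigma|\asymp|\partial_1Q_\sigma|\asymp r_\sigma\lesssim\theta^{|\sigma|}$, and the derivatives of $\Lk_\sigma$ are bounded. Also, $r_{\sigma\tau}\asymp r_\sigma r_\tau$.
\end{lemma}

\begin{proof}
For fixed $u$, the letters up to the $i$-th determine $x_i$ as a function $g_{i+1}(x_{i+1})$. It is the fixed point of $x\mapsto\Phi_i(g_i(x),x_{i+1})$, so $|g_{i+1}'|\asymp\rho_i$. The map $P_\sigma(u,\cdot)$ is the composition of these contractions. By the usual distortion argument, $|\partial_2P_\sigma|$ changes by a bounded factor when $v$ varies. By symmetry, $|\partial_1Q_\sigma|$ changes by a bounded factor when $u$ varies.

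Linearize \eqref{e.orbit} and divide by $\sqrt{1-x_i^2}$. This gives a symmetric three-term recursion with off-diagonal coefficients $K(x_i,x_{i+1})^{-1/2}$. Constancy of its Wronskian yields
\begin{equation}\label{e.wron}
\partial_2P_\sigma/\sqrt{K(P_\sigma,u)}=\partial_1Q_\sigma/\sqrt{K(Q_\sigma,v)}.
\end{equation}
This proves the first assertion. The others follow from Cauchy estimates and \eqref{e.comp}.
\end{proof}

The interaction between the two ends of a string is measured by
$$
\Delta(\sigma)=r_\sigma+\max_{\Dk^2}|\partial_1\partial_2\Lk_\sigma|.
$$
Number the letters of $\sigma$ from $1$ to $|\sigma|$, and put
$$
\Lambda_\sigma=\sum_i\rho_i^{-1},\qquad\Theta_\sigma=\sum_i\rho_i^{-1}\theta^{\min(i,|\sigma|-i)}.
$$

\begin{lemma}\label{l.mixed}
Let $\sigma,\tau$ be nonempty strings.

{\rm (a)} $\Delta(\sigma)\lesssim r_\sigma\Lambda_\sigma\lesssim|\sigma|\theta^{|\sigma|}$ and $\Delta(\sigma\tau)+\Delta(\tau\sigma)\lesssim r_\tau\Lambda_\tau\Delta(\sigma)$.

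{\rm (b)} If $\Theta_\sigma\le A$, then $r_\sigma+|\partial_1\partial_2\Lk_\sigma|\ge c_A\Delta(\sigma)$ everywhere on $\Dk^2$. Moreover, both $\Delta(\sigma\tau)$ and $\Delta(\tau\sigma)$ are at least $c_Ar_\tau\Lambda_\tau^{-1}\Delta(\sigma)$.
\end{lemma}

\begin{proof}
Let $B_\sigma=\partial_1\partial_2\Lk_\sigma/\partial_2P_\sigma$, so that $r_\sigma+|\partial_1\partial_2\Lk_\sigma|\asymp r_\sigma(1+|B_\sigma|)$. For one letter, $B=O(1/\rho)$. Let $\tau$ be one letter and $y=Q_{\sigma\tau}(u,v)$. Then $\Lk_{\sigma\tau}=\Lk_\sigma(u,y)+\log(\pm\partial_2y)$, and so
$$
\partial_1\Lk_{\sigma\tau}-(\partial_1\Lk_\sigma)(u,y)=\partial_2\Lk_\sigma\,\partial_1y+\partial_1\partial_2y/\partial_2y=O(r_\sigma).
$$
Differentiate in $v$ and divide by $\partial_2P_{\sigma\tau}=\partial_2P_\sigma\,\partial_2y$. This gives $B_{\sigma\tau}(u,v)=B_\sigma(u,y)+O(1/\rho)$, with a holomorphic error. Iterating, we obtain for any string $\tau$ and some $y\in\D$,
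$$
B_{\sigma\tau}(u,v)=B_\sigma(u,y)+O(\Lambda_\tau),\qquad|B_\sigma|\lesssim\Lambda_\sigma,\qquad|\partial_2B_\sigma|\lesssim\Theta_\sigma .
$$
By \eqref{e.wron}, reversing $\sigma$ and exchanging $u$ and $v$ changes $\partial_1\partial_2\Lk_\sigma$ by $O(r_\sigma)$. Since $r_\sigma/\rho_i\lesssim\theta^{|\sigma|}$, part (a) follows.

If $\Theta_\sigma\le A$, then $1+|B_\sigma|$ changes by a bounded factor when $v$ varies. By reversal, the same is true when $u$ varies. This gives the first claim in (b). The second follows from $1+|B_\sigma(u,y)|\lesssim\Lambda_\tau(1+|B_{\sigma\tau}(u,v)|)$.
\end{proof}

For an admissible word, put $\ell_w=\Lk_w(1,\cdot)$ and $S(w)=-\ell_w(0)$.

\begin{lemma}\label{l.past}
Let $w=w_*\sigma$ and $\tilde w=\tilde w_*\sigma$. On $\Dk$ we have $|g_w-g_{\tilde w}|\lesssim r_\sigma$ and $|\ell_w'-\ell_{\tilde w}'|\lesssim\Delta(\sigma)$. For every string $\phi$ and every $y\in\Dk$,
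\begin{equation}\label{e.past}
S(w\phi)-S(\tilde w\phi)=\ell_{\tilde w}(y)-\ell_w(y)+O(\Delta(\sigma)).
\end{equation}
Let $u,\tilde u$ be the entries just before $\sigma$ in the solutions for $w,\tilde w$ with right boundary value $0$. If
\begin{equation}\label{e.sep}
\Theta_\sigma\le A\quad\text{and}\quad|u-\tilde u|\ge1/A,
\end{equation}
then $|g_w(0)-g_{\tilde w}(0)|+|\ell_w'(0)-\ell_{\tilde w}'(0)|\ge c_A\Delta(\sigma)$.
\end{lemma}

\begin{proof}
Let $u(v)$ be the entry before $\sigma$ for the boundary value $v$. Then $u'=O(r_\sigma)$. By definition and by \eqref{e.comp},
$$
g_w(v)=Q_\sigma(u(v),v),\qquad\ell_w'(v)=\partial_2\Lk_\sigma(u(v),v)+O(r_\sigma).
$$
The upper bounds follow. Next apply \eqref{e.comp} to $w\phi$ and $\tilde w\phi$. The entries at the junction differ by $O(r_\sigma)$, and so do $g_w'$ and $g_{\tilde w}'$. This gives \eqref{e.past}.

At $v=0$ everything is real. The mean value theorem gives $|g_w-g_{\tilde w}|\gtrsim r_\sigma/A$ and $|\ell_w'-\ell_{\tilde w}'|\ge|\partial_1\partial_2\Lk_\sigma(u^*,0)|/A-O(r_\sigma)$ for some $u^*$. Now use Lemma~\ref{l.mixed}(b).
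\end{proof}

\subsection{Tame Frequencies}

Define the \emph{cost} of level $j$ as $G_j=\log(a_j+2)+a_jI_j\ge1$. The piece $\tau$ of the random word between the cuts at $n$ and $n'$ satisfies
\begin{equation}\label{e.cost}
\log(\Lambda_\tau/r_\tau)\lesssim\sum_{n\le j\le n'}G_j .
\end{equation}
With $p$ as in \eqref{e.tame}, call the level $n$ \emph{$M$-good} if $\sum_{|j-n|\le l}(\log a_j)^p\le M(2l+1)$ for all $l\ge0$. The partial quotients grow subexponentially away from such a level. So $\Theta_\tau\le C_M$ for every piece $\tau$ whose two ends lie within $20$ levels of $M$-good levels.

\begin{lemma}\label{l.ui}
Let $\alpha$ be tame. For large $M$, at most $Cn/M$ levels up to $n$ fail to be $M$-good. Almost surely, for large $n$, the levels up to $n$ have total cost at most $Cn$. For every $\delta>0$ there is $\delta'>0$ such that almost surely, for large $n$, any $\delta'n$ of these levels have total cost at most $\delta n$. The same bounds hold for the expected costs.
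\end{lemma}

\begin{proof}
The first claim is the Hardy--Littlewood maximal inequality. For the others it suffices to show, for every $A\ge2$, that
$$
\limsup_n\frac1n\sum_{j\le n,\ a_j>A}G_j\lesssim(\log A)^{1-p}
$$
almost surely and in the mean. In the mean this follows from \eqref{e.tame}, since $\EE a_jI_j\le1$. By partial summation,
$$
\sum_j\min\Big(\frac1{a_j},\frac{a_j}{j^2}\Big)\lesssim\sum_j\frac{\log^p(a_j+2)}{j\log^p(j+2)}<\infty .
$$
So almost surely only finitely many levels with $a_j>j$ are skipped. For the other levels, $a_jI_j$ has second moment at most $a_j$, and its conditional mean given $w_{j-8}$ is $O(1)$. The martingale strong law, applied in each residue class modulo $8$, finishes the proof.
\end{proof}

Put $S_n=S(w_n)$ and $s_n=\EE S_n$.

\begin{lemma}\label{l.lln}
If $\alpha$ is tame, then $s_n\asymp n$ and $s_{n+1}/s_n\to1$. Almost surely, $S_n=s_n+o(n)$, and both $m(w_n)$ and $\nu_{\alpha,\lambda}(B(E,e^{-s_n}))$ equal $q_n^{-1}e^{o(n)}$.
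\end{lemma}

\begin{proof}
The claims about $s_n$ and $m(w_n)$ follow from Lemmas~\ref{l.chain} and \ref{l.dist} and from \eqref{e.cost}. Cut the word at the multiples of $L$. Then $S_n=\sum_\tau\log(1/r_\tau)+O(n/L)$, summed over the pieces. Given $L$ and $\delta$, the pieces meeting a level with $a_j>A$ contribute $O(\delta n)$ if $A$ is large, almost surely and in the mean. The other terms are bounded and have exponentially decaying correlations, so they obey the strong law. Hence $S_n=s_n+o(n)$.

The ball $B(E,e^{-s_n})$ contains the image of the cylinder of $w_{n+o(n)}$, which gives the lower bound on its measure. For the upper bound, restrict $\PP$ to a set of almost full measure on which $S_n=s_n+o(n)$ uniformly, and let $\nu_0$ be the image measure. The intervals $E_{w_n}((-1,1))$ that now occur have length $e^{-s_n+o(n)}$. By Lemma~\ref{l.coding}, they cover no point more than twice. So $\nu_0(B(x,e^{-s_n}))\le q_n^{-1}e^{o(n)}$. By the differentiation theorem for measures, the same holds for $\nu_{\alpha,\lambda}$ at $\nu_0$-a.e.\ $x$.
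\end{proof}

\section{Convolutions of Sturmian Measures}\label{s.conv}

\begin{theorem}\label{t.conv}
Let $\alpha$ be tame and $\lambda>0$. Suppose that $\nu_{\alpha,\lambda}$ and $\eta$ have window dimensions at least $d$ and $d'$, where $d+d'>1$. Then $\nu_{\alpha,\lambda}*\eta$ is absolutely continuous.
\end{theorem}

The main step is the following nonlinearity statement. A \emph{filling} between two stations is an admissible string leading from one to the other.

\begin{prop}\label{p.nonlin}
Given $\alpha$, $\lambda$, $M$, and $A$, there are $L_0$ and $\eps>0$ with the following property. Let $n$ be $M$-good and $L\ge L_0$. Let the admissible words $w=w_*\sigma$ and $\tilde w=\tilde w_*\sigma$ end at the same cut at $n$, and assume \eqref{e.sep} and $|\sigma|\ge L_0$. Then for every cut at $n+L$ and every continuation $\tau$ from it, there are fillings $\phi,\phi'$ between the two cuts with
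$$
|S(w\phi\tau)-S(\tilde w\phi\tau)-S(w\phi'\tau)+S(\tilde w\phi'\tau)|\ge\eps\Delta(\sigma).
$$
\end{prop}

We will prove this by compactness, and we first describe the limit objects.

\subsection{Limit Curves and the Escape Rate}

Consider admissible words $w$, possibly for different frequencies, that end at stations. Suppose that their final parameters $t_k$ converge to an irrational $t$ with $1/|t|$ tame, and that $g_w\to g$ locally uniformly. We call $g$ a \emph{limit curve}.

In this subsection and the next we restart the numbering at the final station. Thus $|t|=[a_1;a_2,\ldots]$, the $q_n$ belong to $1/|t|$, the last edge is $(\bv_{-1},\bv_0)$, and
$$
\bu_0=-\operatorname{sgn}(t)\bv_{-1},\qquad\bu_1=\bv_0,\qquad\bu_{n+1}=a_n\bu_n+\bu_{n-1}.
$$
A \emph{future} is a finite or infinite string that is admissible for $t$.

Every $X_\bv$ is an integer polynomial in $X_{\bv_{-1}},X_{\bv_0},X_{\bv_0-\bv_{-1}}$. Evaluating this polynomial at $(u,x,Z(u,x))$ gives functions $Y_\bv$ on $\D_R\times\D$ that satisfy \eqref{e.fricke}. Put $f_n=Y_{\bu_n}$. Changing the signs of two of the three arguments changes at most the sign of the polynomial. Hence $f_n(-u,-x)=\pm f_n(u,x)$, and $Y_\bv(g_w(x),x)=\pm X_\bv(E_w(x))$. The induction in Lemma~\ref{l.coding} also gives
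\begin{equation}\label{e.fn}
f_n(u,P_\phi(u,y))=\pm y\qquad\text{for futures $\phi$ ending at level $n$}.
\end{equation}
Let $\Ok$ be the open set where $|f_n|>1$ and $|f_{n+1}|>1$ for some $n\ge1$. The first part of the next proof is the standard escape argument; compare \cite{BIST}.

\begin{lemma}\label{l.green}
Locally on $\Ok$, and for suitable branches, $q_{n-1}^{-1}\log(2f_n)$ converges uniformly to a holomorphic function $\Gamma$ with $d\Gamma\ne0$. The function $\Gk=\operatorname{Re}\Gamma$ is positive, and it tends to $0$ as one approaches a point at which $(f_n)$ is bounded. It depends continuously on $t$, as long as \eqref{e.tame} holds uniformly.
\end{lemma}

\begin{proof}
The bases $(\bu_n,\bu_{n+1})$ are joined by steps in which one vector is replaced by the sum of both. Since $|f_1|<1$, a point of $\Ok$ has a first such basis with $|Y_\bv|,|Y_{\bv'}|>1$, and there $|Y_{\bv-\bv'}|\le1$. By \eqref{e.fricke}, $|Y_{\bv+\bv'}|>|Y_\bv Y_{\bv'}|$. This inequality and the bounds $|Y_\bv|,|Y_{\bv'}|>1$ hold in a neighborhood, and they pass to all later bases. So $|f_n|\ge e^{cq_{n-1}}$ there for large $n$.

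Write \eqref{e.fricke} as $2Y_{\bv+\bv'}=4Y_\bv Y_{\bv'}\big(1-Y_{\bv-\bv'}/(2Y_\bv Y_{\bv'})\big)$. Then $y_n=\log(2f_n)$ obeys
$$
y_{n+1}=a_ny_n+y_{n-1}+O(a_ne^{-cq_{n-2}}).
$$
By tameness, the errors decay faster than any exponential, and $q_n\le C^n$. The homogeneous recursion has the solutions $q_{n-1}$ and $(-1)^nm_{n-1}$. Variation of constants gives $y_n-q_{n-1}\Gamma\to0$ uniformly, for some holomorphic $\Gamma$. It also gives continuity in $t$.

By \eqref{e.fricke}, the form $dY_\bv\wedge dY_{\bv'}/(Y_{\bv+\bv'}-Y_\bv Y_{\bv'})$ equals $\pm du\wedge dx/\sqrt K$ for every basis. Along our bases, $Y_{\bv+\bv'}/(Y_\bv Y_{\bv'})\to2$. So $dy_n\wedge dy_{n+1}$ does not tend to $0$, and hence $d\Gamma\ne0$.

Finally, put $N_\bv=C\max(1,|Y_\bv|)$ with $C$ large. Then \eqref{e.fricke} gives $N_{\bv+\bv'}\le N_\bv N_{\bv'}$. Therefore $\Gk\le q_{n-1}^{-1}\log(N_{\bu_n}N_{\bu_{n+1}})$ for every $n$, which proves the remaining claim.
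\end{proof}

For a finite future $\phi$, let $x_\phi(y)$ solve $x=P_\phi(g(x),y)$. For an infinite future, $P_\phi(u)$ and $x_\phi$ are defined as limits. Let $\Kk\subset(-1,1)$ be the set of all these points $x_\phi$. The sequence $f_n(g(x),x)$ is bounded for $x\in\Kk$, since a skipped $\bu_n$ is a sum or difference of two consecutive vertices of the path.

Call $x_\phi$ \emph{central} if all but finitely many labels of $\phi$ are $0$. One of the two integers adjacent to $t_i$ is even and has modulus at least $2$, so a letter with label $0$ is always available. Hence the central points are dense in $\Kk$. For such letters $\Phi$ is odd, so $x_i\to0$ along a central solution.

\begin{lemma}\label{l.gaps}
Let $g$ be a limit curve.

{\rm (a)} $\Kk$ is a Cantor set.

{\rm (b)} Every central point has a complex neighborhood $\Omega$ in which, for large $n$, each solution of $|f_n(g(x),x)|\le1$ has the form $x_\phi(y)$, where $\phi$ ends at level $n$ and $y=\pm f_n(g(x),x)$. In particular, $(g(x),x)\in\Ok$ for $x\in\Omega\setminus\Kk$.

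{\rm (c)} Arbitrarily close to every central point, the function $\Gk(g(x),x)$ on $\R\setminus\Kk$ has local maxima with $\partial_1\Gk>0$ and local maxima with $\partial_1\Gk<0$.
\end{lemma}

\begin{proof}
(a) Let two futures end at the same level. By \eqref{e.fn} and the implicit function theorem, their functions $P_\phi(\cdot,0)$ are either identical or nowhere equal. By Lemma~\ref{l.chain}(b), any two infinite futures are limits of such pairs. By Hurwitz's theorem, the same alternative holds for them. So whether $x_\phi=x_{\phi'}$ does not depend on $g$.

It follows that $\Kk$ is homeomorphic to the set of energies coded by one cylinder, for a frequency at which the parameter $t$ occurs. That set lies in a spectrum of zero measure \cite{BIST}. It has no isolated points, since the density of states has no atoms.

(b) Take a long prefix $\phi_0$ of the central future, ending at a station $\bv_i=\pm\bu_j$. One of $\bu_{j+1}$ and $\bu_{j+1}-\bu_j$ has the form $\pm\bv_{i+1}\pm\bv_i$. Since $x_i$ and $x_{i+1}$ are small, the corresponding $|Y|$ is close to $\sqrt{1+\kappa^2}$. Choose a disc $\Omega\Subset x_{\phi_0}(\D)$ around the central point, with $|Y|>1$ on its closure. Both properties persist for $g_w$ close to $g$.

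Let $n\ge j+2$ and $x\in\Omega$, and suppose that $|f_n(g_w(x),x)|<R$. By Lemma~\ref{l.coding}, $E_w(x)=E_{w'}(y)$ for some $y\in\D_R$ and some word $w'$ ending at level $n$. All half-traces along its path, other than the first and the last, lie in $\D$. So $w'$ cannot skip level $j$. By the disjointness in Lemma~\ref{l.coding}, its prefix ending at level $j$ is $w\phi_0$. This proves the claim for $g_w$, and we pass to the limit.

If $x\in\Omega$ and $(g(x),x)\notin\Ok$, the claim applies for infinitely many $n$. Hence $x\in\Kk$.

(c) On a gap of $\Kk$ inside $\Omega$, the function $\Gk(g(x),x)$ is positive and analytic, and it tends to $0$ at both ends. So it has a strict local maximum. There $\partial_1\Gk\ne0$, because $d\Gamma$ is real and nonzero. If $g$ is odd, then, $\Gk$ being even, the opposite point is a strict local maximum with the opposite sign of $\partial_1\Gk$.

In general, follow the central future to the cuts at $M$-good levels tending to infinity, with $M$ large. Each prefix $\phi$ gives a new limit curve $g_\phi(y)=Q_\phi(g(x_\phi(y)),y)$. Along a subsequence, these converge to a limit curve. It is odd, because $Q_\sigma(0,\cdot)$ is odd when all labels of $\sigma$ vanish. By Lemma~\ref{l.green}, $g_\phi$ therefore has local maxima of both kinds in $(-1,1)$ for arbitrarily long $\phi$.

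Now deform $g$ to $g+\mu$. The escape rates along the old and the new curve correspond under $x_\phi$, up to a positive constant factor. Moreover, $\partial_\mu g_\phi=\partial_1Q_\phi/(1-g'\partial_1P_\phi)$ has constant sign on $(-1,1)$. So both kinds of local maxima occur for $g$ in the small interval $x_\phi((-1,1))$.
\end{proof}

\subsection{Rigidity}

Let $z$ be a univalent function near $\overline\D$, and let $\dot g,\dot z$ be holomorphic near $\overline\D$. Assume that all three are real on $\R$. Deform the curve to $g+\mu\dot g$ and its coordinate to $z+\mu\dot z$. Let $z_\phi(y,\mu)$ be the deformed coordinate of the deformed point $x_\phi(y)$, and put
$$
U_\phi(y)=\partial_\mu\log\partial_yz_\phi(y,\mu)\big|_{\mu=0}.
$$

\begin{lemma}\label{l.rigid}
Suppose that $|U_\phi|\le Cr_\phi\Lambda_\phi$ on $\D$ for all nonempty finite futures $\phi$. Then $\dot g\equiv0$ and $\dot z'\equiv0$.
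\end{lemma}

\begin{proof}
If $\dot g\equiv0$, then $U_\phi=(\dot z'/z')\circ x_\phi$. So $\dot z'$ vanishes on $\Kk$, and hence everywhere.

Suppose that $\dot g\not\equiv0$. Choose a central point and a neighborhood $\Omega$ as in Lemma~\ref{l.gaps}(b), with $\dot g\ne0$ on $\Omega$. We use $z$ as the variable. Choose a disc $\Omega'\Subset\Omega$ around the central point whose boundary avoids $\Kk$. Regard $f_n$ and $\Gamma_n=q_{n-1}^{-1}\log f_n$ on the deformed curve as functions of $(z,\mu)$. At $\mu=0$, put
$$
W_n=\partial_z^2\Gamma_n\,\partial_\mu\Gamma_n-\partial_z\Gamma_n\,\partial_z\partial_\mu\Gamma_n=(\partial_z\Gamma_n)^2\,\partial_z\Big({-\frac{\partial_\mu f_n}{\partial_zf_n}}\Big).
$$
Locally uniformly on $\Omega\setminus\Kk$, this converges to $W=\Gamma_{zz}\Gamma_\mu-\Gamma_z\Gamma_{z\mu}$.

We claim that $W$ extends holomorphically to $\Omega'$. The poles of $W_n$ in $\Omega'$ are zeros of $f_n$. By Lemma~\ref{l.gaps}(b), they are among the points $z_\phi(0,0)$ with $\phi$ ending at level $n$. There are at most $q_{n-1}$ of these. Since $f_n(z_\phi(y,\mu),\mu)=\pm y$, near such a point we have
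$$
W_n\,dz=\frac{U_\phi(y)}{q_{n-1}^2\,\partial_yz_\phi}\,\frac{dy}{y^2}.
$$
Here $|\partial_yz_\phi|\asymp r_\phi$, and $\Lambda_\phi\lesssim\sum_{j\le n}(a_j+2)^3=e^{o(n)}$. So for fixed $l\ge0$, the residues of $z^lW_n$ add up to at most $e^{o(n)}/q_{n-1}$ in modulus, which tends to $0$. Thus $\oint_{\partial\Omega'}z^lW\,dz=0$ for all $l\ge0$. Since $\Omega'\setminus\Kk$ is connected, the claim follows.

At a real local maximum we have $\Gamma_z=0$, $\Gamma_{zz}\le0$, and $\Gamma_\mu=\dot g\,\partial_1\Gk$. By Lemma~\ref{l.gaps}(c), $W$ therefore takes both nonnegative and nonpositive values arbitrarily close to each central point in $\Omega'$. So $W$ vanishes at all these points, and hence $W\equiv0$. Then $\Gamma_\mu$ is a constant multiple of $\Gamma_z$, and it vanishes at the local maxima. This contradicts $\dot g\,\partial_1\Gk\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.nonlin}]
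Otherwise there are counterexamples with $L,|\sigma|\to\infty$ and $\eps\to0$. In each of them, let $c_0$ be the value of $S(w\phi\tau)-S(\tilde w\phi\tau)$ for one filling. Since $n$ is $M$-good, we may assume that $g_w$ converges to a limit curve $g$.

By Lemma~\ref{l.chain}(b), a fixed future $\phi$ is eventually a prefix of a filling. Apply \eqref{e.past} with $\sigma\phi$ in place of $\sigma$. By Lemma~\ref{l.mixed}(a), we get on $\Dk$
\begin{equation}\label{e.flat}
|\ell_{\tilde w\phi}-\ell_{w\phi}-c_0|\lesssim(\eps+r_\phi\Lambda_\phi)\Delta(\sigma).
\end{equation}
For empty $\phi$, the bound is $O(\Delta(\sigma))$.

Define $z$ and $\tilde z$ by $z(0)=\tilde z(0)=0$, $\log z'=\ell_w-\ell_w(0)$, and $\log\tilde z'=\ell_{\tilde w}-\ell_w(0)-c_0$. Along a subsequence, $z$ converges to a univalent function, and
$$
(g_{\tilde w}-g_w)/\Delta(\sigma)\to\dot g,\qquad(\tilde z-z)/\Delta(\sigma)\to\dot z .
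$$
Since $\Delta(\sigma)\to0$, dividing \eqref{e.flat} by $\Delta(\sigma)$ gives $|U_\phi|\lesssim r_\phi\Lambda_\phi$ in the limit. By Lemma~\ref{l.rigid}, $\dot g\equiv0$ and $\dot z'\equiv0$. This contradicts the last assertion of Lemma~\ref{l.past}.
\end{proof}

\subsection{The Distribution of Scales}

\begin{proof}[Proof of Theorem~\ref{t.conv}]
We apply Proposition~\ref{p.crit}, with $\Fk_n$ generated by $w_n$ and $E_n=E_{w_n}(0)$. Condition (i) is Lemma~\ref{l.lln}. To construct $\Ck_n$, we choose constants $\delta,M,L,L',H$ in this order. The number $\delta$ is small and depends only on $\lambda$. Each of the others is large in terms of its predecessors.

\emph{The partition.} Consider the levels $j\in[10,n/2]$ for which both $j$ and $j+L$ are $M$-good. Select among them greedily $n_1<\dots<n_N$ with $n_{i+1}\ge n_i+L+L'$. By Lemma~\ref{l.ui}, $N\ge n/(8L')$ for large $n$. Let $y_i$ be the filling between the cuts at $n_i$ and $n_i+L$. An atom of $\Ck_n$ prescribes all these cuts, and all of $w_n$ except the fillings $y_i$.

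The mass of a word depends only on its last station. So on such an atom the $y_i$ are independent, and each is uniform on a set whose size is bounded in terms of $M$ and $L$. The words in one atom have the same law of continuations, and they share a suffix of at least $n/5$ letters. The last part of (ii) therefore follows from Lemmas~\ref{l.past} and \ref{l.mixed}(a). It remains to prove \eqref{e.spread}.

\emph{Mixed differences.} We verify the hypotheses of Lemma~\ref{l.dolg}. For $i<k$, let $\sigma_{i,k}$ be the string between $y_i$ and $y_k$, and put $D_{i,k}=C\Delta(\sigma_{i,k})$. Hypothesis (1) is \eqref{e.past}.

For hypothesis (3), choose a value of $y_i$ that makes a long move from $(n_i+L-10,1)$. This is possible by Lemma~\ref{l.chain}(b). The first letter of this move has $3\le|b|\le C_M$. Obtain a second value of $y_i$ by changing its label. Let $\sigma$ be the string after this letter and before $y_k$. The two entries $u,\tilde u$ at this letter solve
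$$
b\arcsin x-F(x,g(x))-F(x,P_\sigma(x,0))=c,
$$
with the same function $g$ and different labels $c$. The left side is Lipschitz in $\arcsin x$ with constant $|b|+O(1)$. So \eqref{e.sep} holds with $A=A(M)$. Also, $\Delta(\sigma)\ge c_M\Delta(\sigma_{i,k})$ by Lemma~\ref{l.mixed}(b). Proposition~\ref{p.nonlin} now fixes $L$ and gives (3), with a constant that does not depend on $L'$.

Let $G^{(k)}\ge L'$ be the total cost of the levels in $[n_{k-1}+L,n_k]$. It is constant on the atom. For large $L'$, Lemma~\ref{l.mixed} and \eqref{e.cost} give
\begin{equation}\label{e.steps}
\begin{gathered}
\max(D_{i-1,k},D_{i,k+1})\le e^{-cL'}D_{i,k},\\
D_{i,k}\ge e^{-CG^{(k)}}D_{i,k-1}\quad(i<k-1),\qquad D_{k-1,k}\ge e^{-CG^{(k)}},
\end{gathered}
\end{equation}
where $c$ and $C$ depend only on $\lambda$. In particular, hypothesis (2) holds.

\emph{Counting active indices.} Let $1\le|\xi|\le e^{\gamma n}$ with $\gamma$ small, and let $k(i)$ be the least $k>i$ with $|\xi|D_{i,k}\le1$. By \eqref{e.steps}, it exists for all $i\le N/2$. If $k(i)=k>i+1$, then $1<|\xi|D_{i,k-1}\le e^{CG^{(k)}}$. So each $k$ equals $k(i)$ for at most $C_1G^{(k)}/L'$ indices $i$, where $C_1$ depends only on $\lambda$. We take $\delta=1/(32C_1)$.

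Call $k$ heavy if $G^{(k)}>H$. By Lemma~\ref{l.ui}, the following holds almost surely for large $n$. There are at most $Cn/H$ heavy indices. By the greedy choice, their intervals contain at most $C(L'+1)n/H+Cn/M\le\delta'n$ levels. Hence they have total cost at most $\delta n$.

So $k(i)$ is heavy for at most $C_1\delta n/L'\le N/4$ indices $i$. The other indices $i\le N/2$ satisfy $|\xi|D_{i,k(i)}\ge e^{-CH}$. They give at least $c'n$ distinct values $k(i)$, whatever the fillings are. By Lemma~\ref{l.dolg}, on our atom $U$,
$$
|\EE[e^{\mathrm i\xi S_n}\mid U]|\le e^{-c''n}\qquad(1\le|\xi|\le e^{\gamma n}).
$$
Decrease $\gamma$ so that $\gamma\le c''$. Esseen's inequality bounds $\PP(S_n\in J\mid U)$ by $C|J|\int_{|\xi|\le1/|J|}|\EE[e^{\mathrm i\xi S_n}\mid U]|\,d\xi$, and \eqref{e.spread} follows.
\end{proof}

\section{The Density of States Measure of the Square Sturmian Hamiltonian}\label{s.main}

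Let $\nu^{(2)}$ be the measure \eqref{e.conv}.

\begin{theorem}\label{t.small}
There is an absolute constant $\lambda^*>0$ such that $\nu^{(2)}$ is absolutely continuous for all tame $\alpha_1,\alpha_2$ and all $\lambda_1,\lambda_2\in(0,\lambda^*)$.
\end{theorem}

\begin{theorem}\label{t.all}
Let $\alpha$ be regular. For every $\lambda>0$, the measure $\nu_{\alpha,\lambda}$ has an exact dimension $d(\alpha,\lambda)$. For every compactly supported exact-dimensional probability measure $\eta$, the convolution $\nu_{\alpha,\lambda}*\eta$ is absolutely continuous if $d(\alpha,\lambda)+\dim\eta>1$, and singular if $d(\alpha,\lambda)+\dim\eta<1$. In particular, for regular $\alpha_1,\alpha_2$ and all $\lambda_1,\lambda_2>0$,
$$
\nu^{(2)}\text{ is }\begin{cases}\text{absolutely continuous}&\text{if }d(\alpha_1,\lambda_1)+d(\alpha_2,\lambda_2)>1,\\ \text{singular}&\text{if }d(\alpha_1,\lambda_1)+d(\alpha_2,\lambda_2)<1.\end{cases}
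$$
For each $\lambda_1$, equality occurs only for a discrete set of $\lambda_2$.
\end{theorem}

\begin{theorem}\label{t.counter}
There is an irrational $\alpha$ with $\sum_{j\le n}\log a_j=o(n)$ such that $\nu_{\alpha,\lambda_1}*\nu_{\alpha,\lambda_2}$ is singular for all $\lambda_1,\lambda_2>0$.
\end{theorem}

\begin{remark}
Equal frequencies and equal couplings are allowed throughout. In the Fibonacci case, Theorem~\ref{t.small} answers Questions 4 and 5 of \cite{DGS}. The three theorems together address Question 7 there.
\end{remark}

Theorem~\ref{t.small} follows from Theorem~\ref{t.conv} and the next statement, applied with $d=\frac23$.

\begin{prop}\label{p.weak}
For every $d<1$ there is $\lambda_d>0$ such that $\nu_{\alpha,\lambda}$ has window dimension at least $d$ for all tame $\alpha$ and all $\lambda\in(0,\lambda_d)$.
\end{prop}

\begin{proof}
By Lemma~\ref{l.lln}, it suffices to prove, for a given $\eps>0$ and all $\lambda<\lambda(\eps)$, that
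\begin{equation}\label{e.goal}
s_{n'}-s_n\le(1+2\eps)\log(q_{n'}/q_n)+o(n')\qquad\text{uniformly in }n\le n'.
\end{equation}
Below, $\lambda\le1$ and all implied constants are absolute. Along the solution for the random word we have $x_{i-1}=g_i(x_i)$, where $g_i$ is determined by the preceding letters. Call $\log|dx_{i+1}/dx_i|=-\log|g_{i+1}'(x_{i+1})|$ the \emph{contribution} of the $i$-th letter. Up to an error bounded in terms of $\lambda$, $S_n$ is the sum of the contributions of the letters of $w_n$.

\emph{One letter.} Put $\varphi_i=\arcsin x_i$, $y=\cos\varphi_i$, $b=b_i$, and $K_\pm=K(x_i,x_{i\pm1})$. We have $|\partial_\varphi F|\le\kappa/(\kappa^2+y^2)$. By the Schwarz--Pick lemma,
\begin{equation}\label{e.pick}
y^2|g_i'(x_i)|\le1-x_{i-1}^2 .
\end{equation}
So differentiating \eqref{e.orbit} gives
\begin{equation}\label{e.one}
\Big|\frac{dx_{i+1}}{dx_i}\Big|\le\frac{\sqrt{K_+}}{y^2}\Big(|b|+\frac{2\kappa}{\kappa^2+y^2}+\frac{1-x_{i-1}^2}{\sqrt{K_-}}\Big)\lesssim\frac{|b|}{y^3}.
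\end{equation}
Equation \eqref{e.orbit} also gives $|b|(\frac\pi2-|\varphi_i|)\ge\cos F(x_i,x_{i\pm1})$. This means that
$$
\kappa\le\sqrt{K_\pm}\lesssim|b|y(\kappa+y).
$$
Hence either $y\gtrsim1/|b|$ or $\kappa\lesssim|b|y^2$. In both cases $\kappa\le\sqrt{K_\pm}\lesssim b^2y^2$. Since $1-x_{i-1}^2\le K_-/y^2$, the middle expression in \eqref{e.one} is also $O(b^4)$.

Given $b$, the label is uniformly distributed, and the $j$-th label from either end forces $y\ge(j-1)/|b|$. So the expected contribution of the letter is at most $\log|b|+C$. The expected number of forced letters per level is at most $1$. Therefore the piece between the cuts at $n$ and $n+L$ has expected contribution at most
\begin{equation}\label{e.crude}
\mathsf h+CL,\qquad\text{where }\mathsf h=\log(q_{n+L-1}/q_{n-1})\gtrsim L .
\end{equation}

\emph{Pieces with bounded partial quotients.} Let $L$ be large, and suppose that $a_n,\ldots,a_{n+L}\le A$. We claim that the expected contribution is at most $(1+C/\log L)\mathsf h$ once $\lambda<\lambda(A,L)$.

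Let $\bv_k,\bv_l$ be the vertices at the two cuts. Since $\kappa\lesssim b^2y^2$, the differences $F(x_i,x_{i\pm1})-\varphi_{i\pm1}$ tend to $0$ uniformly for $k\le i<l$ as $\lambda\to0$. Multiply \eqref{e.orbit} by $\beta_i$ and sum over these $i$. The sum telescopes, and $|\beta_{l-1}/\beta_{k-1}|$ is exponentially small in $L$. So for small $\lambda$,
$$
|\beta_{k-1}\varphi_k-\beta_k\varphi_{k-1}-\zeta_k|\le|\beta_{k-1}|/L .
$$
Thus $|\varphi_k|>\frac\pi2-\frac1L$ forces $|\zeta_k|\ge\frac\pi2m(w_n)-2|\beta_{k-1}|/L$. By Lemma~\ref{l.chain}(a), the sum of $|\beta_{k-1}|$ over all possible $w_n$ is at most $4$. So by \eqref{e.zeta}, this event has probability $O(1/L)$. By the bound $O(b^4)$, its share of the expected contribution is at most
$$
C\mathsf h/L+C\sum_{n<j\le n+L}\min(a_j/L,1)\lesssim\mathsf h/\log L .
$$

Off this event, write $\bv_l=\mathsf a\bv_k-\mathsf b\bv_{k-1}$. The coefficients are determinants, and they satisfy $|\mathsf a|+|\mathsf b|\lesssim e^{\mathsf h}(1+a_{n+L}I_{n+L})$. We have $x_l=\pm f(x_{k-1},x_k,Z(x_{k-1},x_k))$, where $f$ is one of finitely many trace polynomials. If $\kappa$ is replaced by $0$ in $Z$, this expression becomes $\pm\cos(\mathsf a\arccos x_k-\mathsf b\arccos x_{k-1})$. By \eqref{e.pick}, its derivative along $x_{k-1}=g_k(x_k)$ is then $O(L^2(|\mathsf a|+|\mathsf b|))$.

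The derivative of $\sqrt K$ along this curve is $(1-x_{k-1}^2)/\sqrt K$ times a factor of modulus at most $2$, again by \eqref{e.pick}. Since $\cos\varphi_k\gtrsim1/L$, restoring $\kappa$ changes $dx_l/dx_k$ by an amount that tends to $0$ uniformly with $\lambda$. So the complementary event contributes at most $\mathsf h+C\log L$ in the mean. This proves the claim.

\emph{Conclusion.} Choose $L$ with $C/\log L\le\eps$, then $A$ with $2CL\le\eps\log A$, and then $\lambda$. Cut at the multiples of $L$. A partial quotient $a_j>A$ spoils at most two pieces. By \eqref{e.crude}, these cause an excess of at most $2CL\le\eps\log a_j$. The two end pieces contribute $o(n')$. This proves \eqref{e.goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.all}]
Let $\tau$ be the piece between the cuts at $j$ and $j+L$. By Lemma~\ref{l.chain}(a), $\EE\log(1/r_\tau)$ is a continuous function of the partial quotients around $j$. The parity of $j$ is irrelevant, since the substitution $x_i\mapsto(-1)^ix_i$ reverses the signs of all $b_i$ and permutes the labels.

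Average the decomposition in the proof of Lemma~\ref{l.lln} over the $L$ possible offsets. Let $n$, $A$, and $L$ tend to infinity, in this order. By regularity, $s_n/n$ converges to some $\chi(\lambda)>0$. Similarly, $\frac1n\log q_n=\frac1n\sum_{j\le n}\log T_j+o(1)$ converges. By Lemma~\ref{l.lln}, $\nu_{\alpha,\lambda}$ has the exact dimension $d(\alpha,\lambda)=\lim(\log q_n)/s_n$.

Absolute continuity now follows from Theorem~\ref{t.conv}. If the sum of the dimensions is less than one, then $\nu_{\alpha,\lambda}\times\eta$ is carried by a set of Hausdorff dimension less than one. So is its image under addition, which is therefore singular.

For the last claim, note that $\sup_\D|h|<1$ persists for complex $\lambda$ near a positive value, and with it the construction of $P_\sigma$. So the functions $s_n/n$ extend to harmonic functions of $\lambda$ that are uniformly bounded below. By Harnack's theorem, $\chi$ is real analytic. It is not constant, since $\chi\ge\frac12\log R\to\infty$ as $\lambda\to\infty$.
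\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.counter}]
For each large $j$, put $a_n=\lfloor2^j\log\log j\rfloor$ at $\lfloor2^j/(j\log j)\rfloor$ evenly spread indices $n\in[2^j,2^{j+1})$. Put $a_n=1$ otherwise. Then $\sum_{j\le n}\log a_j=o(n)$. Along the special indices, $a_n/n\to\infty$ and $\sum1/a_n=\infty$.

By Lemma~\ref{l.chain} and the conditional Borel--Cantelli lemma, almost surely infinitely many special levels $n$ are skipped. For these, $m(w_n)\ge e^{-Cn}$, while $w_n$ has at least $a_n-1$ letters. So its cylinder is mapped to a set of diameter $O(\theta^{a_n})$. Hence, for every $\lambda>0$, the lower local dimension of $\nu_{\alpha,\lambda}$ is $0$ almost everywhere.

Let $\alpha_0=\frac{\sqrt5-1}2$, and let $\chi_0(\lambda)$ be the exponent from the previous proof for this frequency. The special indices have density zero, and $m(w_n)=\alpha_0^{\,n+o(n)}$. In the decomposition of $S_n$ into pieces, discard those close to a special index. Each discarded term is bounded below. The strong law for the remaining terms gives $\liminf S_n/n\ge\chi_0(\lambda)$. So the upper local dimension of $\nu_{\alpha,\lambda}$ is almost everywhere at most $d(\alpha_0,\lambda)$. By \cite{DGY}, this number is strictly smaller than the Hausdorff dimension of the Fibonacci spectrum, and in particular it is less than $1$.

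Therefore $\nu_{\alpha,\lambda_1}\times\nu_{\alpha,\lambda_2}$ has lower local dimension at most $d(\alpha_0,\lambda_2)<1$ almost everywhere. It is carried by a set of Hausdorff dimension less than one, and the convolution is singular.
\end{proof}

\section{Questions and Open Problems}\label{s.open}

\begin{enumerate}
\item Is $\nu^{(2)}$ singular on the critical curve $d(\alpha_1,\lambda_1)+d(\alpha_2,\lambda_2)=1$ for typical frequencies?
\item Our densities are only known to be in $L^1$. Are they in $L^2$ at weak coupling for all frequencies of bounded type?
\item Condition \eqref{e.tame} is sharp among logarithmic moment conditions, but we do not expect it to be necessary. For which $\alpha$ exactly does the conclusion of Theorem~\ref{t.small} hold?
\item The density of states is an average over the phases. For a typical frequency, are the individual spectral measures absolutely continuous at weak coupling?
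\end{enumerate}

\appendix

\section{A Cancellation Lemma}

We give a version of Dolgopyat's argument \cite{D} on a product space. Let $y_1,\ldots,y_N$ be independent, each uniform on a set with at most $K_0$ elements, and let $S$ be a real function of them. For $i<k$, an \emph{$(i,k)$-difference} is an expression
$$
S(p,\sigma,f)-S(p',\sigma,f)-S(p,\sigma,f')+S(p',\sigma,f'),
$$
where $p,p'$ are values of $(y_1,\ldots,y_i)$ and $f,f'$ are values of $(y_k,\ldots,y_N)$. Let $D_{i,k}$ be positive functions of $\sigma=(y_{i+1},\ldots,y_{k-1})$. Fix $\xi\in\R$ and $c_1>0$. Let $k(i)$ be the least $k>i$ with $|\xi|D_{i,k}\le1$, or $\infty$ if there is none. Call $i$ \emph{active} if $k(i)<\infty$ and $|\xi|D_{i,k(i)}\ge c_1$.

\begin{lemma}\label{l.dolg}
Let $c\in(0,1)$, and let $\vartheta>0$ be small enough in terms of $c$. Assume the following.
\begin{enumerate}
\item Every $(i,k)$-difference has modulus at most $D_{i,k}$.
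\item $\max(D_{i-1,k},D_{i,k+1})\le\vartheta D_{i,k}$.
\item For all values of the other coordinates, some $(i,k)$-difference in which only $y_i$ and $y_k$ vary has modulus at least $cD_{i,k}$.
\end{enumerate}
If the active indices always produce at least $m$ distinct values $k(i)$, then $|\EE e^{\mathrm i\xi S}|\le e^{-c_2m}$, where $c_2>0$ depends only on $c$, $c_1$, and $K_0$.
\end{lemma}

\begin{proof}
Let $F_i=\EE[e^{\mathrm i\xi S}\mid y_{i+1},\ldots,y_N]$. We construct majorants $H_i\ge|F_i|$ by
$$
H_0=1,\qquad H_i=\EE_{y_i}[\chi_iH_{i-1}].
$$
Here $\chi_i=1-\delta$ if $i$ is active and $(y_i,y_{k(i)})$ equals a selected pair, and $\chi_i=1$ otherwise. The pair will depend only on $y_{i+1},\ldots,y_{k(i)-1}$, and $\delta\le\frac14$ is small in terms of $cc_1$. By (2), $k(i)$ is nondecreasing in $i$. So $H_i$ does not depend on the coordinates after $k(i)$.

We prove simultaneously that if $y$ and $y'$ agree in the coordinates $i+1,\ldots,k-1$, then for every value $p$ of $(y_1,\ldots,y_i)$,
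\begin{equation}\label{e.LY}
\big|F_i(y)e^{-\mathrm i\xi S(p,y)}-F_i(y')e^{-\mathrm i\xi S(p,y')}\big|\le2|\xi|D_{i,k}H_i(y).
\end{equation}
For $i=0$ the left side vanishes. To pass from $i-1$ to $i$, average over $y_i$. By (1), replacing $y_i$ by $p_i$ in the phases costs at most $|\xi|D_{i,k}H_{i-1}$. So by (2), the left side is at most $(1+2\vartheta)|\xi|D_{i,k}\EE_{y_i}H_{i-1}$. This implies \eqref{e.LY}, whichever pair is selected.

It remains to select the pair so that $|F_i|\le H_i$. Fix $y_{i+1},\ldots,y_{k-1}$ such that $i$ is active with $k(i)=k$, and put $\eps=|\xi|D_{i,k}\in[c_1,1]$. Fix a value $p$ of $(y_1,\ldots,y_{i-1})$ and a reference value of the tail $(y_{k+1},\ldots,y_N)$. By (3), choose values $a,a'$ of $y_i$ and $z,z'$ of $y_k$.

Suppose first that $|F_{i-1}|\le\frac12H_{i-1}$ at one of the four pairs, for some tail. By \eqref{e.LY}, we then have $|F_{i-1}|\le\frac34H_{i-1}$ at this pair for all tails, and we select it.

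Otherwise, \eqref{e.LY} shows that for $y_i=a$ and for $y_i=a'$, the argument of $F_{i-1}e^{-\mathrm i\xi S(p,\cdot)}$ varies by $O(\vartheta\eps)$ as $y_k$ and the tail vary. The phase difference $\xi S(p,a,\cdot)-\xi S(p,a',\cdot)$ changes by at most $\vartheta\eps$ with the tail. At the reference tail, it changes by an amount between $c\eps$ and $1$ when $z$ is replaced by $z'$. So for one of these two values, say $z$, the numbers $F_{i-1}$ at $(a,z)$ and $(a',z)$ make an angle of at least $c\eps/3$, for all tails. Each of them has modulus more than half of its majorant. We select whichever of $(a,z)$ and $(a',z)$ has the smaller $H_{i-1}$. Then $|F_i|\le H_i$ if $\delta$ is a small multiple of $(cc_1)^2$.

By Cauchy--Schwarz, $H_i^2\le\bar\chi_i\,\EE_{y_i}H_{i-1}^2$. Here $\bar\chi_i=1-\delta/K_0$ if $i$ is active and $y_{k(i)}$ takes the selected value, and $\bar\chi_i=1$ otherwise. Hence $|\EE e^{\mathrm i\xi S}|^2\le\EE\prod_i\bar\chi_i$. Reveal the coordinates in increasing order. Whether $k=k(i)$ for some active $i$, and which value is selected, is known before $y_k$ is revealed. So the last expectation is at most $(1-\delta/K_0^2)^m$.
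\end{proof}

\begin{thebibliography}{BIST}

\bibitem[ARW]{ARW} A.~Algom, F.~Rodriguez Hertz, Z.~Wang, Absolutely continuous convolutions and projections of fractal measures, arXiv:2609.36035.

\bibitem[BBL]{BBL} R.~Band, S.~Beckus, R.~Loewy, The dry ten Martini problem for Sturmian Hamiltonians, preprint (2024).

\bibitem[BIST]{BIST} J.~Bellissard, B.~Iochum, E.~Scoppola, D.~Testard, Spectral properties of one-dimensional quasi-crystals, \textit{Comm. Math. Phys.} \textbf{125} (1989), 527--543.

\bibitem[CQ]{CQ} J.~Cao, Y.~Qu, Almost sure dimensional properties for the spectrum and the density of states of Sturmian Hamiltonians, arXiv:2310.07305.

\bibitem[DG]{DG} D.~Damanik, A.~Gorodetski, Sums of regular Cantor sets of large dimension and the Square Fibonacci Hamiltonian, arXiv:1601.01639.

\bibitem[DGS]{DGS} D.~Damanik, A.~Gorodetski, B.~Solomyak, Absolutely continuous convolutions of singular measures and an application to the square Fibonacci Hamiltonian, \textit{Duke Math. J.} \textbf{164} (2015), 1603--1640.

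\bibitem[DGY]{DGY} D.~Damanik, A.~Gorodetski, W.~Yessen, The Fibonacci Hamiltonian, \textit{Invent. Math.} \textbf{206} (2016), 629--692.

\bibitem[D]{D} D.~Dolgopyat, On decay of correlations in Anosov flows, \textit{Ann. of Math.} \textbf{147} (1998), 357--390.

\bibitem[HT]{HT} A.~Hatcher, W.~Thurston, Incompressible surfaces in 2-bridge knot complements, \textit{Invent. Math.} \textbf{79} (1985), 225--246.

\bibitem[ICF]{Cone} Invariant cone field for Sturmian trace maps, arXiv:2612.41141.

\bibitem[JL]{JL} S.~Jang, A.~Luna, Almost-sure constancy for the dimensions of the spectra of bounded-type Sturmian Hamiltonians, arXiv:2612.34690.

\bibitem[JS]{JS} X.~Jin, T.~Sahlsten, Absolute continuity of projections and dimension conservation for self-similar sets and measures, arXiv:2609.29301.

\bibitem[Le]{L} G.~Leclerc, Fourier decay of equilibrium states and the Fibonacci Hamiltonian, arXiv:2507.23731.

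\bibitem[Lu]{Lu} A.~Luna, On the spectrum of Sturmian Hamiltonians of bounded type in a small coupling regime, arXiv:2408.01637.

\bibitem[O]{O} T.~Ohtsuki, Ideal points and incompressible surfaces in two-bridge knot complements, \textit{J. Math. Soc. Japan} \textbf{46} (1994), 51--87.

\bibitem[Q]{Q} Y.~Qu, Exact-dimensional property of density of states measure of Sturm Hamiltonian, arXiv:1609.02347.

\bibitem[R]{R} L.~Raymond, A constructive gap labelling for the discrete Schr\"odinger operator on a quasiperiodic chain, preprint (1995).

\bibitem[TZ]{TZ} M.~Tsujii, Z.~Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, \textit{Ann. of Math.} \textbf{197} (2023), 65--158.

\end{thebibliography}

\end{document}
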